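\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{ex}{Example}
\newtheorem*{rems}{Remarks}
\newtheorem*{notation}{Notation}

\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\cO}{\overline{\Omega}}
\numberwithin{equation}{section}

\begin{document}

\title{Parker's problem between inclined plates:\\
spontaneous discontinuities and two stream functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study force-free magnetic fields whose lines are anchored in two plane plates.
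The plates make an angle $\beta\in(0,\pi]$, which may be arbitrarily small. The
initial field is a potential field without zeros or separatrices, and one plate
slides rigidly in the direction common to both. Parker conjectured that smooth
motions of the footpoints can leave such a field with no continuous equilibrium to
relax to. We prove this in the present geometry, for fields that share the
translation invariance of the data. If the region is wide enough, the current
density becomes unbounded at a finite displacement along the branch of equilibria
issuing from the potential field. For a range of larger displacements there is no
regular equilibrium, and the energy minimizer is a weak equilibrium with an interior
discontinuity. Without the invariance, we deduce that no smooth equilibrium is
isolated. The proofs rest on the representation $B=\nabla f\times\nabla g$ and its
variational structure, used by Buffoni and Wahl\'en for small data.
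\smallskip

\noindent
{\em Mathematics subject classification (2020):} 76W05, 35Q31, 35J20, 35B44, 85A30.
\end{abstract}

\section{Introduction}

A magnetic field in a perfectly conducting medium of negligible pressure is in
equilibrium if
\begin{equation}\label{eq:ff}
\curl B\times B=0,\qquad \Div B=0 .
\end{equation}
These are also the steady Euler equations with constant Bernoulli function. When the
field lines are anchored in the boundary, a motion of the medium cannot change which
boundary points they connect. Parker \cite{Pa72,Pa94} conjectured that a smooth
displacement of these footpoints can produce a connectivity that no continuous
solution of \eqref{eq:ff} possesses, so that the field becomes discontinuous as it
relaxes. The question is of most interest for fields without zeros or separatrices,
where nothing in the topology marks a place for the discontinuity; see the reviews
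\cite{PH,Low}.

We work in $D=\Omega\times\RR$, with coordinates $(x,z)$, where in polar coordinates
\[
\Omega=\{x\in\RR^2:\ 1<r<R,\ 0<\theta<\beta\},\qquad 0<\beta\le\pi,\quad R\ge10,
\]
and we put $\Lambda=\log R$. The sides $\theta=0$ and $\theta=\beta$ are the
\emph{plates}, and the sides $r=1$ and $r=R$ are the \emph{walls}. The potential field
\[
B_0=\nabla\log r\times\nabla z=-e_\theta/r
\]
is transversal to the plates and tangent to the walls. Let the plate $\theta=0$ slide
a distance $d\ge0$ in the $z$ direction. The normal component of the field is
unchanged, and the line starting at $(r,\beta,z)$ must now end at $(r,0,z+d)$. One
field with these properties is the real-analytic field
$\nabla\log r\times\nabla(z+d\theta/\beta)$.

The data do not depend on $z$, and we mainly consider fields with the same invariance,
\[
B=(\partial_2f,-\partial_1f,b),\qquad f,b\colon\Omega\to\RR .
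\]
Their energy is $E(f,b)=\int_\Omega|B|^2\,dx$. The pair $(f,b)$ is called
\emph{admissible} for the displacement $d$ if
\begin{description}
\item[(A1)] $f\in H^1(\Omega)\cap C(\cO)$, $f=\log r$ on $\partial\Omega$, and
$b\in L^2(\Omega)$;
\item[(A2)] for every open $U\subset\Omega$, the maximum and the minimum of $f$ over
$\overline U$ are attained on $\partial U$;
\item[(A3)] $\displaystyle\int_\Omega\varphi(f)\,b\,dx=d\int_0^\Lambda\varphi(c)\,dc$
for all $\varphi\in C[0,\Lambda]$.
\end{description}
By (A1) and (A2), $0\le f\le\Lambda$. Condition (A3) is an equality of measures, so it
extends to bounded Borel functions $\varphi$. If $B$ is continuous and $\nabla f$ does
not vanish, then (A2) is automatic and (A3) says exactly that every field line has the
required endpoints (see the Appendix). The three conditions are also preserved under
weak $L^2$ limits of $B$ (see Section \ref{sec:min}).

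An admissible pair is a \emph{regular equilibrium} if $B\in C(\cO)\cap W^{1,1}(\Omega)$,
$\nabla f\ne0$ on $\cO$, and \eqref{eq:ff} holds almost everywhere. It is a
\emph{weak equilibrium} if $\Div(B\otimes B-\frac12|B|^2\Id)=0$ in the sense of
distributions in $D$. Finally, let $\omega=\Omega\cap\{3<r<9\}$.

\begin{thm}\label{thm:main}
For every $\beta\in(0,\pi]$ there is $M>0$ such that the following holds whenever
$R\ge10$ and
\begin{equation}\label{eq:range}
M\Lambda^2\le d_1\le\frac{R^2}{M\Lambda}.
\end{equation}
\begin{itemize}
\item[(i)] There is no regular equilibrium with displacement $d_1$.
\item[(ii)] The energy attains its minimum over the pairs that are admissible for
$d_1$. Every minimizer is a weak equilibrium, and its gradient $\nabla f$ does not
coincide almost everywhere on $\omega$ with a continuous vector field.
\item[(iii)] There is a connected set of triples $(d,f,b)$ in
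$[0,d_1)\times C^1(\cO)\times C(\cO)$, containing the potential field $(0,\log r,0)$,
such that each $(f,b)$ is a regular equilibrium with displacement $d$ and H\"older
continuous current $\curl B$. On this set, $\max_{\cO}|\curl B|$ is unbounded.
\end{itemize}
\end{thm}

For fields that may depend on $z$, there is the following consequence.

\begin{cor}\label{cor:3d}
Assume \eqref{eq:range}. Let $B\in C^1(\overline D)$ solve \eqref{eq:ff} and have the
same normal component on $\partial D$ as $B_0$. Suppose that every field line runs from
some point $(r,\beta,z)$ to $(r,0,z+d_1)$. Then $B$ depends on $z$. Its small
translates are therefore distinct solutions of the same problem, so $B$ is not
isolated and, if it is periodic in $z$, it is not a strict local minimizer of the
energy per period.
\end{cor}

\begin{rems}$ $
\begin{itemize}
\item
For any angle, the interval \eqref{eq:range} is non-empty once $R$ is large. The case
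$\beta=\pi$ is an arcade standing on a single plane. No attempt is made to obtain a
realistic value of $M$.
\item
The discontinuity in (ii) occurs in the open set $\omega$, at a distance from the walls
and the corners. Part (iii) shows that regular equilibria do exist for small $d$, so
there is no incompatibility in the boundary data.
\item
The theorem does not settle every form of Parker's conjecture. We do not treat
Parker's original configuration of parallel plates, and we do not exclude the
continuous families of symmetry-breaking equilibria allowed by Corollary \ref{cor:3d}.
Nor do we describe the singular set in (ii), although we expect it to contain a curve.
\end{itemize}
\end{rems}

The inclination of the plates cannot simply be dropped.

\begin{ex}
Replace $\Omega$ by a rectangle with plates $x_1=0$ and $x_1=L$, and $B_0$ by $(1,0,0)$.
If the plate $x_1=L$ slides a distance $d$, the constant field $(1,0,d/L)$ is an
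equilibrium with the right connectivity, however large $d$ is.
\end{ex}

Our starting point is the idea of Buffoni and Wahl\'en \cite{BW} of taking two stream
functions as the unknowns. Write $B=\nabla f\times\nabla g$. Since $f$ and $g$ are
constant on field lines, the connectivity becomes the Dirichlet condition
\[
f=\log r\ \text{ on }\partial D,\qquad g=z\ \text{ for }\theta=0,\qquad
g=z+d\ \text{ for }\theta=\beta,
\]
and \eqref{eq:ff} is the Euler--Lagrange equation of
$\int|\nabla f\times\nabla g|^2$, a principle that goes back to Grad and Rubin
\cite{GR}. In \cite{BW} the quadratic part of this functional is shown to be positive
near a constant field, which gives local uniqueness and, through a Nash--Moser
iteration, existence. We use the same structure far from the initial field, in two ways.

The first is the variation $(f,g)\mapsto(h(f),g)$. It multiplies $B$ by $h'(f)$ and so
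moves flux from some field lines to others. At an equilibrium it shows that
$\int|B|\,dl$ is comparable on all lines. As every line has to advance by $d$ in the $z$
direction, the axial field $b$ must then be uniformly small. This is proved for regular
equilibria in Section \ref{sec:axial} and for minimizers in Section \ref{sec:min}.

The second is convexity. With $f$ as an independent variable, the energy is locally
strictly convex, and the term containing $b$ cancels when two fields with the same
relation $b=F(f)$ are compared. In Section \ref{sec:barrier} this gives a comparison
principle that requires no bound on the current. It shows that a continuous field with
small $b$ keeps its innermost lines in a region of bounded area. There they cannot
carry the axial flux demanded by (A3), which is the desired contradiction. Informally,
these lines must escape to large $r$, and the surrounding field presses their outgoing
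and returning parts against each other.

In Section \ref{sec:branch} we construct the branch in (iii). For $z$-invariant fields
the loss of derivatives can be avoided, and a degree argument takes the place of the
Nash--Moser scheme.

Existence of force-free fields with small current was proved in \cite{Bi,KNW} with the
current prescribed at the inflow, and in \cite{BW} with the connectivity prescribed. For
large footpoint motions, van Ballegooijen \cite{vB}, Antiochos \cite{An} and Cowley,
Longcope and Sudan \cite{CLS} gave physical arguments that continuous footpoint motions
do not produce current sheets in fields of simple topology. Numerical studies have
pointed in both directions \cite{LRCS,CPH,ZHQB}. The familiar examples of current sheets
involve a zero of the field \cite{Sy} or a separatrix \cite{LW}. The rigorous
obstructions of Cieliebak and Volkov \cite{CV} and of Enciso and Peralta-Salas \cite{EP}
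come from recurrent field lines, of which there are none here. Closest in spirit are the
studies by Aly \cite{Aly} and Uzdensky \cite{Uz} of twisted axisymmetric fields in
unbounded regions. The picture of field lines expanding at finite shear is theirs, and
\cite{Uz} argues on physical grounds that a current sheet can result. As far as we know,
Theorem \ref{thm:main} is the first published proof that a smooth footpoint motion forces
a discontinuity in a force-free field all of whose lines join two plates transversally.

Two further tools are borrowed. The nonlocal equation obtained by prescribing the axial
flux between flux surfaces is due to Grad, Hu and Stevens \cite{GHS}; see also
\cite{LS}. The change of unknown in Lemma \ref{lem:barrier} adapts a device associated
with Modica's gradient bound \cite{Mo,CGS}.

\section{A bound on the axial field}
\label{sec:axial}

The planar part of the Maxwell stress of $B$ is $-T$, where
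\[
T=\nabla f\otimes\nabla f-\tfrac12\big(|\nabla f|^2-b^2\big)\Id .
\]
In this section we combine the identity $\Div T=0$ with the variation $h(f)$.

\begin{notation}
In Sections \ref{sec:axial}--\ref{sec:min}, $C$ denotes positive constants that depend
only on $\beta$. We write $\Sigma$ for the union of the two plates in $\partial\Omega$,
$n$ for the outer normal, and $a\wedge a'=a_1a_2'-a_2a_1'$. In the coordinates
$(u,\theta)$, $u=\log r$, the set $\Omega$ is the rectangle $(0,\Lambda)\times(0,\beta)$.
The Dirichlet integral keeps its form in these coordinates, and
$dx=e^{2u}\,du\,d\theta$.
\end{notation}

\begin{prop}\label{prop:regular}
Let $(f,b)$ be a regular equilibrium with displacement $d>0$. Then $\Div T=0$, and
$b=F(f)$ for a continuous function $F$ satisfying
\begin{equation}\label{eq:Fbound}
0\le F\le C\Big(\frac{\Lambda^2}{d}+\frac{\Lambda d}{R^2}\Big).
\end{equation}
\end{prop}

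\begin{proof}
The third component of $\curl B\times B=0$ reads $\nabla f\wedge\nabla b=0$. The level
sets of $f$ in $\Omega$ are connected arcs of length at least $2\sin(\beta/2)$ (see the
Appendix). Using $f$ as a local $C^1$ coordinate, we obtain $b=F(f)$ with $F$ absolutely
continuous on $[0,\Lambda]$. The other two components then give
\begin{equation}\label{eq:GS}
\Delta f+F(f)F'(f)=0,
\end{equation}
and hence $\Div T=(\Delta f+F(f)F'(f))\nabla f=0$. By the coarea formula, (A3) becomes
\begin{equation}\label{eq:FV}
F(c)V(c)=d,\qquad V(c)=\int_{\{f=c\}}\frac{dl}{|\nabla f|}.
\end{equation}
In particular $F\ge0$. Write $E=E(f,b)$, and note that $E\ge\beta\Lambda$, by the
Cauchy--Schwarz inequality on the segments $\theta=\text{const}$.

\medskip\noindent
{\bf First step.}
Let $I\subset[0,\Lambda]$ be an interval and $h(c)=|I\cap[0,c]|/|I|$. Multiply
\eqref{eq:GS} by $h(f)$ and integrate. By \eqref{eq:FV},
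\[
\int_\Omega h(f)F(f)F'(f)\,dx=d\int_0^\Lambda hF'\,dc
=dF(\Lambda)-\int_\Omega h'(f)\,b^2\,dx .
\]
Since $0\le h\le1$ and $h(0)=0$, it follows that
\[
\frac1{|I|}\int_{\{f\in I\}}|B|^2\,dx
=\int_{\partial\Omega}h(f)\,\partial_nf\,dl+dF(\Lambda)\le N,
\]
where
\[
N=\int_\Sigma|\partial_nf|\,dr+\int_{\{r=R\}}|\partial_nf|\,dl+dF(\Lambda).
\]
The left-hand side is at least $d|I|^{-1}\int_IF\,dc$. Letting $I$ shrink to a point,
and then taking $I=[0,\Lambda]$, we find
\begin{equation}\label{eq:N}
d\max F\le N,\qquad E\le\Lambda N .
\end{equation}

\medskip\noindent
{\bf Second step.}
We estimate $N$ from the identity
$\int_{\partial\Omega}Tn\cdot\xi\,dl=\int_\Omega T:\nabla\xi\,dx$, which is valid for
$\xi\in C^1(\cO)$ because $T\in C(\cO)\cap W^{1,1}(\Omega)$. For both choices of $\xi$
below, $|\nabla\xi|\le C$, so that the right-hand side is at most $CE$.

First take $\xi=(2\theta/\beta-1)\,re_\theta$. On the walls, $\xi$ is tangential and $Tn$
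is normal. On the plates, $\xi=rn$ and
$Tn\cdot n=\frac12((\partial_nf)^2+b^2-r^{-2})$. Hence
\[
\int_\Sigma r(\partial_nf)^2\,dr\le CE+2\Lambda\le CE,
\qquad\text{and so}\qquad
\int_\Sigma|\partial_nf|\,dr\le C\sqrt{\Lambda E}\le CE .
\]
Next take $\xi=(r-1)e_r$, which vanishes on the inner wall. On the plates,
$Tn\cdot\xi=(1-r^{-1})\partial_nf$. Therefore
\[
(R-1)\int_{\{r=R\}}\big((\partial_nf)^2+F(\Lambda)^2\big)\,dl\le CE .
\]
The outer wall has length $\beta R$, so that
$\int_{\{r=R\}}|\partial_nf|\,dl\le C\sqrt E$ and $F(\Lambda)\le C\sqrt E/R$.

\medskip\noindent
{\bf Conclusion.}
By the second step and \eqref{eq:N},
\[
N\le C\Big(\sqrt\Lambda+\frac dR\Big)\sqrt E
\le C\Big(\sqrt\Lambda+\frac dR\Big)\sqrt{\Lambda N}.
\]
Thus $N\le C(\Lambda^2+\Lambda d^2/R^2)$, and \eqref{eq:Fbound} follows from
\eqref{eq:N}.
\end{proof}

\section{Confinement of the inner field lines}
\label{sec:barrier}

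We now show that a small axial field is incompatible with a large displacement, provided
that $\nabla f$ is continuous in $\omega$. No regularity of $F$ is assumed. This is
essential, since a small $F$ may still produce an arbitrarily large current in
\eqref{eq:GS}. Put $m_0=200^{-22}$.

\begin{prop}\label{prop:confine}
Let $(f,b)$ be admissible for the displacement $d$, with $b=F(f)$ for a Borel function
$F\colon\RR\to[0,m_0]$. If $f\in C^1(\omega)$ and $\Div T=0$ in $\omega$ in the sense of
distributions, then $d\le18\pi$.
\end{prop}

The proof propagates a lower bound for $f$ along the arc $r=6$, by means of the next
lemma.

\begin{lem}\label{lem:barrier}
Under the hypotheses of Proposition \ref{prop:confine}, let $x_0\in\RR^2$ with
$|x_0|=6$, and let $100\,m_0\le m\le1$. If $f\ge m$ on $\cO\cap\{|x-x_0|\le1\}$, a set
which may be empty, then $f\ge m/200$ on $\cO\cap\{|x-x_0|\le2\}$.
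\end{lem}

\begin{proof}
Let $\delta=m/100$, so that $0\le F\le\delta$. For $c\ge-\delta$ define
\[
k(c)=2(c+2\delta),\qquad q(c)=\sqrt{k(c)^2-F(c)^2},\qquad
\Psi(c)=\int_{-\delta}^c\frac{dc'}{q(c')}.
\]
Since $k/2\le q\le k$, the function $\Psi$ is increasing and locally bi-Lipschitz, and
\begin{equation}\label{eq:Psi}
\Psi(0)>0,\qquad\Psi(\delta/2)\le\log\tfrac52<1,\qquad\Psi(m)\ge\tfrac12\log102>2 .
\end{equation}
Write $s=|x-x_0|$. We claim that
\begin{equation}\label{eq:claim}
\Psi(f)+s\ge3\quad\text{on }\cO\cap\{1\le s\le3\}.
\end{equation}
This proves the lemma, because for $1\le s\le2$ it gives $\Psi(f)\ge1$, and thus
$f>\delta/2$.

\medskip\noindent
{\bf First step.}
Suppose that the minimum $t$ of $\Psi(f)+s$ on this compact set is less than $3$, and
let it be attained at $x_*$. The set lies in $\{3\le r\le9\}$, so it does not meet the
walls. On the plates it has $f\ge\log3>m$. By \eqref{eq:Psi}, $x_*$ is therefore neither
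on the plates nor on the circles $s=1$ and $s=3$. Hence $x_*\in\omega$ is an interior
minimum point.

Choose Cartesian coordinates $(y_1,y_2)$ centred at $x_0$ in which $x_*=(0,-s_*)$, where
$1<s_*<3$, and put $c_*=f(x_*)\ge0$. For small $\tau>0$,
\[
\Psi\big(f(0,-s_*+\tau)\big)\ge\Psi(c_*)+\tau ,
\]
so that $\partial f/\partial y_2>0$ at $x_*$. Near $x_*$, the level curves of $f$ are thus
graphs $y_2=Y(y_1,c)$, where $Y$ is of class $C^1$ near $(0,c_*)$ and $Y_c>0$. We compare
them with the circular arcs
\[
Z(y_1,c)=-\sqrt{S(c)^2-y_1^2},\qquad S(c)=t-\Psi(c).
\]
The function $Z$ is Lipschitz, and $S(c_*)=s_*$. The minimum property says that
$|(y_1,Y)|\ge S(c)$. Hence, on a small disc around $(0,c_*)$ on which $S>1$,
\begin{equation}\label{eq:touch}
Z-Y\ge0,\qquad (Z-Y)(0,c_*)=0 .
\end{equation}

\medskip\noindent
{\bf Second step.}
In the variables $(y_1,c)$ the Dirichlet energy has the density $L(\nabla Y)$, where
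\[
L(p_1,p_2)=\frac{1+p_1^2}{2p_2},\qquad p_2>0 .
\]
The Hessian of $L$ is positive definite, since $L_{p_1p_1}=1/p_2$ and
$\det L''=1/p_2^4$. Let $\zeta(y_1,c)\ge0$ be of class $C^1$ with compact support in the
disc. We test $\Div T=0$ with the vector field $\xi=(0,\zeta(y_1,f))$, for which
\[
T:\nabla\xi=f_{y_2}\Big(f_{y_1}\zeta_{y_1}
+\tfrac12\big(|\nabla f|^2+F(f)^2\big)\zeta_c\Big).
\]
As $f_{y_1}=-Y_{y_1}/Y_c$ and $|\nabla f|^2=(1+Y_{y_1}^2)/Y_c^2$, a change of variables
gives
\begin{equation}\label{eq:Y}
\iint\Big(-L'(\nabla Y)\cdot\nabla\zeta+\tfrac12F(c)^2\zeta_c\Big)\,dy_1\,dc=0 .
\end{equation}
On the other hand, $S'=-1/q$ almost everywhere, and a direct computation yields
$L'(\nabla Z)=(qy_1/S,\,-q^2/2)$. Since $q^2+F^2=k^2$,
\begin{equation}\label{eq:Z}
\begin{aligned}
\iint\Big(-L'(\nabla Z)\cdot\nabla\zeta+\tfrac12F(c)^2\zeta_c\Big)\,dy_1\,dc
&=\iint\Big(-\frac{qy_1}{S}\zeta_{y_1}+\frac{k^2}{2}\zeta_c\Big)\,dy_1\,dc\\
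&=\iint\Big(\frac qS-2k\Big)\zeta\,dy_1\,dc\le-\iint k\zeta\,dy_1\,dc .
\end{aligned}
\end{equation}

\medskip\noindent
{\bf Conclusion.}
When \eqref{eq:Z} is subtracted from \eqref{eq:Y}, the terms with $F$ cancel. For
$w=Z-Y$ we obtain
\begin{equation}\label{eq:super}
\iint a\nabla w\cdot\nabla\zeta\,dy_1\,dc\ge\iint k\zeta\,dy_1\,dc,\qquad
a=\int_0^1L''(\nabla Y+\tau\nabla w)\,d\tau .
\end{equation}
Both $\nabla Y$ and $\nabla Z$ stay in a compact convex subset of $\{p_2>0\}$, so $a$ is
bounded, measurable and uniformly positive definite. A continuous, non-negative $H^1$
supersolution of such an operator that vanishes at an interior point of a disc vanishes
identically \cite[Theorem 8.19]{GT}. Thus $w=0$ by \eqref{eq:touch}, which contradicts
\eqref{eq:super} because $k>0$. This proves \eqref{eq:claim}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:confine}]
Let $x^j=6(\cos\frac j6,\sin\frac j6)$ for $j=-2,\ldots,19$. Consecutive points are at
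distance less than $1$. The closed unit disc around $x^{-2}$ lies in the open lower
half-plane, so it does not meet $\cO$. We apply Lemma \ref{lem:barrier} successively at
the points $x^j$, with $m=200^{-j-2}$. As $19/6>\pi$, the result is $f\ge m_0$ on
$\cO\cap\{r=6\}$.

By (A2), $f\ge m_0$ on $\cO\cap\{r\ge6\}$. The set $\{f<m_0\}$ therefore has area at
most $18\beta$, and (A3) gives
\[
d\,m_0=\int_{\{f<m_0\}}b\,dx\le18\pi m_0 .\qedhere
\]
\end{proof}

Under \eqref{eq:range}, the right-hand side of \eqref{eq:Fbound} with $d=d_1$ is at most
$2C/M$. We fix $M>18\pi$ so large that $2C/M\le m_0$, where $C$ is the larger of the
constants in Proposition \ref{prop:regular} and Proposition \ref{prop:min} below. Then
$d_1>18\pi$, and Theorem \ref{thm:main}(i) follows from Propositions \ref{prop:regular}
and \ref{prop:confine}, with $F$ extended by zero outside $[0,\Lambda]$.

\begin{proof}[Proof of Corollary \ref{cor:3d}]
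Suppose that $B$ is independent of $z$. Then $B=(\partial_2f,-\partial_1f,b)$, and the
condition on the normal component allows us to choose $f=\log r$ on $\partial\Omega$. A
critical point of $f$ would give a vertical field line or a zero of $B$, and neither
joins the plates. By the Appendix, $(f,b)$ is admissible for $d_1$. It is then a regular
equilibrium, contrary to Theorem \ref{thm:main}(i).
\end{proof}

\section{The relaxed state}
\label{sec:min}

A minimizer has no a priori regularity up to the boundary, so the boundary integrals of
Section \ref{sec:axial} are not available. We replace them by a comparison argument.

\begin{prop}\label{prop:min}
For each $d>0$ the energy attains its minimum over the admissible pairs. Every minimizer
is a weak equilibrium, it satisfies $\Div T=0$, and $b=F(f)$ almost everywhere for a
Borel function $F$ obeying \eqref{eq:Fbound}.
\end{prop}

\begin{proof}
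{\bf First step.}
We exhibit an admissible pair with
\begin{equation}\label{eq:Ebound}
E\le C\big(\Lambda^3+\Lambda^2d^2/R^2\big).
\end{equation}
Let $\ell(u)=\Lambda\max\{u-\Lambda+1,0\}$. Let $\chi(\theta)$ equal $1$ at $0$ and
$\beta$, vanish on $[\beta/3,2\beta/3]$, and be affine on the two remaining intervals.
Put
\[
f=\ell(u)+\big(u-\ell(u)\big)\chi(\theta).
\]
Let $b=3d\Lambda e^{-2u}/\beta$ on $(\Lambda-1,\Lambda)\times(\beta/3,2\beta/3)$, and
$b=0$ elsewhere. Conditions (A1) and (A3) are immediate, and (A2) holds because $f$ is
non-decreasing in $u$. Finally, $|\partial_uf|+|\partial_\theta f|\le C\Lambda$ and
$\int_\Omega b^2\,dx\le Cd^2\Lambda^2/R^2$, which gives \eqref{eq:Ebound}.

\medskip\noindent
{\bf Second step.}
Consider a sequence of admissible pairs $(f_j,b_j)$ with energy at most $E_0$. Given
$x\in\cO$ and a small $\epsilon>0$, the Courant--Lebesgue lemma provides a radius in
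$(\epsilon,\sqrt\epsilon)$ such that, on the part in $\Omega$ of the circle with this
radius and centre $x$, the variation of $f_j$ is at most
$(4\pi E_0/|\log\epsilon|)^{1/2}$. Together with (A2) and the boundary condition, this
shows that the $f_j$ are equicontinuous on $\cO$. Along a subsequence, $f_j$ converges
uniformly and weakly in $H^1$, and $b_j$ converges weakly in $L^2$. Conditions (A1)--(A3)
pass to the limit, and the energy is lower semicontinuous. Hence a minimizer exists. Let
$(f,b)$ be any minimizer and $E$ its energy, which satisfies \eqref{eq:Ebound}.

Replacing $b$ by its orthogonal projection onto the Borel functions of $f$ in
$L^2(\Omega)$ preserves (A3). By minimality, $b=F(f)$. If $\mu$ is the image of Lebesgue
measure under $f$, then (A3) reads
\begin{equation}\label{eq:mu}
F\,d\mu=d\cdot dc\quad\text{on }[0,\Lambda],
\end{equation}
and so we may take $F\ge0$.

Let $\xi\in C_c^\infty(\Omega,\RR^2)$ and $\Phi=\mathrm{id}+\epsilon\xi$, with
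$|\epsilon|$ small. The pair $(f,\,b/\det\Phi')\circ\Phi^{-1}$ is admissible, and the
derivative of its energy at $\epsilon=0$ is $-2\int_\Omega T:\nabla\xi\,dx$. Hence
$\Div T=0$.

\medskip\noindent
{\bf Third step.}
Let $I\subset[0,\Lambda]$ be an interval, let $\epsilon>0$ be small, and put
\[
t=\frac{\epsilon|I|}{\Lambda},\qquad h(c)=(1+t)c-\epsilon\,|I\cap[0,c]| .
\]
Then $h$ maps $[0,\Lambda]$ onto itself, $\frac12\le h'\le\frac32$ and
$|h(c)-c|\le\Lambda t$. The pair $(h(f),h'(f)b)$ satisfies (A2) and (A3). Since
$(1+t)^2-(1+t-\epsilon)^2\ge\epsilon$, its energy is
\[
\int_\Omega h'(f)^2|B|^2\,dx\le(1+t)^2E-\epsilon\int_{\{f\in I\}}b^2\,dx
=(1+t)^2E-\epsilon d\int_IF\,dc .
\]

The boundary values on the plates are now $h(u)$ instead of $u$. To restore them, we
compress this pair affinely in $\theta$ into the sector $t\le\theta\le\beta-t$ and
multiply its second component by $\lambda=\beta/(\beta-2t)$. This preserves (A3) and
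increases the energy by at most the factor $\lambda$. In the layer $0\le\theta\le t$ we
use
\[
\widetilde f=u+\frac\theta t\big(h(u)-u\big),\qquad\widetilde b=0,
\]
and we use the mirror image of this in the layer $\beta-t\le\theta\le\beta$. In the
layers, $\frac12\le\partial_u\widetilde f\le\frac32$ and
$|\partial_\theta\widetilde f|\le\Lambda$. Their total energy is thus at most
$2\Lambda t(\frac94+\Lambda^2)\le4\Lambda^3t$.

The glued pair $(\widetilde f,\widetilde b)$ satisfies (A1) and (A3). To check (A2) we
use the criterion in the Appendix. A component of $\{\widetilde f>c\}$ that meets a
closed layer reaches the outer wall through that layer. Any other component corresponds
to a component of $\{h(f)>c\}$ that does not meet the plates, so it meets a wall. The
sets $\{\widetilde f<c\}$ are treated in the same way. By minimality,
\[
E\le\lambda\Big((1+t)^2E-\epsilon d\int_IF\,dc\Big)+4\Lambda^3t .
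\]
Subtracting $E$, dividing by $\epsilon|I|$ and letting $\epsilon\to0$, we get
\[
\frac d{|I|}\int_IF\,dc\le\Big(2+\frac2\beta\Big)\frac E\Lambda+4\Lambda^2 .
\]

\medskip\noindent
{\bf Conclusion.}
By \eqref{eq:Ebound}, the bound \eqref{eq:Fbound} holds outside a Borel set of Lebesgue
measure zero. On this set $F>0$, so by \eqref{eq:mu} it is also $\mu$-null. We may
redefine $F$ to be zero there without changing $b$.

The planar components of $\Div(B\otimes B-\frac12|B|^2\Id)$ are $-\Div T=0$. The third
component is the divergence of
$F(f)(\partial_2f,-\partial_1f)=(\partial_2,-\partial_1)\int_0^fF\,dc$, which vanishes
too. Thus the minimizer is a weak equilibrium.
\end{proof}

Theorem \ref{thm:main}(ii) follows. Indeed, for $d=d_1$ we have $0\le F\le m_0$. If
$\nabla f$ were continuous on $\omega$, Proposition \ref{prop:confine} would give
$d_1\le18\pi$.

\section{A branch of equilibria by the Leray--Schauder method}
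\label{sec:branch}

In this section $R$ is fixed and constants may depend on it. We solve \eqref{eq:GS} with
$F=d/V$. The term $FF'$ then contains second derivatives of $f$, and the main point is
to recast the equation as a compact fixed-point problem.

Let
\[
X=\log r+\big(W^{2,4}(\Omega)\cap W_0^{1,4}(\Omega)\big)\subset C^{1,1/2}(\cO).
\]
In the coordinates $(u,\theta)$, a function vanishing on $\partial\Omega$ extends by odd
reflections to a doubly periodic one. This has three standard consequences. The
Laplacian is an isomorphism from $W^{2,4}\cap W_0^{1,4}$ onto $L^4$. Functions that are
smooth on $\cO$ are dense in $X$. If $f\in X$ and $\Delta f$ is bounded, then $\nabla f$
is log-Lipschitz, with a norm controlled by $\|\Delta f\|_{L^\infty}+1$.

We work in the open set $\sO=\{f\in X:\nabla f\ne0\text{ on }\cO\}$, which is the union
of the closed sets
\[
\sO_\nu=\{f\in X:\ \|f\|_{W^{2,4}}\le\nu,\ |\nabla f|\ge1/\nu\},\qquad\nu=1,2,\ldots
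\]
For $f\in\sO$ and $\varphi\in L^1(\Omega)$, put
\[
\langle\varphi\rangle(c)=\int_{\{f=c\}}\varphi\,\frac{dl}{|\nabla f|},
\qquad\text{so that}\qquad
\int_\Omega\zeta(f)\varphi\,dx=\int_0^\Lambda\zeta\,\langle\varphi\rangle\,dc
\]
for bounded $\zeta$. With $\rho=|\nabla f|^{-2}$, define
\[
V=\langle1\rangle,\qquad W=\langle\rho\rangle,\qquad G=V'+\langle\rho\,\Delta f\rangle .
\]

\begin{lem}\label{lem:compact}
On each $\sO_\nu$, the functions $V$, $W$ and $G$ are bounded in $C^{1/2}[0,\Lambda]$,
and $V$ has a positive lower bound. As elements of $C[0,\Lambda]$, they depend
continuously on $f\in\sO$.
\end{lem}

\begin{proof}
The lower bound holds because the level curves have length at least $2\sin(\beta/2)$.
Let $\varphi\in W^{1,4}(\Omega)$ and $\zeta\in C_c^\infty(0,\Lambda)$. Writing
$\zeta'(f)=\rho\,\nabla f\cdot\nabla(\zeta(f))$ and integrating by parts, we find
\begin{equation}\label{eq:deriv}
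\langle\varphi\rangle'=\langle\Div(\varphi\rho\nabla f)\rangle
-e^c\,[\varphi\rho\,\partial_nf]_c ,
\end{equation}
where $[\,\cdot\,]_c$ is the sum of the values at the two endpoints of the curve
$\{f=c\}$. For $\varphi=1$, this bounds $V$ in $W^{1,1}$, and hence in $L^\infty$. By
H\"older's inequality, $\langle\,\cdot\,\rangle$ is then bounded from $L^p(\Omega)$ to
$L^p(0,\Lambda)$ for every $p$. Now \eqref{eq:deriv} bounds $V$ and $W$ in $W^{1,4}$.

Write $\nabla f=|\nabla f|(\cos\vartheta,\sin\vartheta)$ with
$\vartheta\in W^{1,4}(\Omega)$. Then
$\Div(\rho\nabla f)=-\rho\,\Delta f+2\rho\,\nabla f\wedge\nabla\vartheta$, and
\eqref{eq:deriv} gives
\[
G=2K-e^c\,[\rho\,\partial_nf]_c,\qquad K=\langle\rho\,\nabla f\wedge\nabla\vartheta\rangle .
\]
The endpoint term is bounded in $C^{1/2}$. To estimate $K$ we may assume, by density,
that $f$ is smooth. By Stokes' theorem,
\[
\int_0^\Lambda\zeta'K\,dc
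=\int_{\partial\Omega}\zeta(f)\rho\,d\vartheta
-\int_\Omega\zeta(f)\,\nabla\rho\wedge\nabla\vartheta\,dx .
\]
Let $\alpha_0(c),\alpha_\beta(c)\in(-\frac\pi2,\frac\pi2)$ be the angles from $e_r$ to
$\nabla f$ at the endpoints of $\{f=c\}$ on the plates $\theta=0$ and $\theta=\beta$.
Since $\partial_rf=e^{-c}$ at these points, $\rho$ equals $e^{2c}\cos^2\alpha_0$ and
$e^{2c}\cos^2\alpha_\beta$ there. The boundary integral is therefore
$\int_0^\Lambda\zeta e^{2c}J'\,dc$, where
\[
J(c)=\int_{\alpha_\beta(c)}^{\alpha_0(c)}\cos^2\alpha\,d\alpha
\]
is bounded in $C^{1/2}$. Consequently
\[
(K+e^{2c}J)'=\langle\nabla\rho\wedge\nabla\vartheta\rangle+2e^{2c}J ,
\]
and the right-hand side is bounded in $L^2$. As $K$ is bounded in $L^1$, it is bounded
in $C^{1/2}$.

Finally, $V$, $W$ and $G$ depend continuously on $f$ as distributions, directly from
their definitions. The H\"older bounds turn this into uniform convergence.
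\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(iii)]
{\bf First step.}
For $d\ge0$ and $f\in\sO$, put
\[
\sigma=-\frac{d^2G}{V^3+d^2W}\in C^{1/2}[0,\Lambda],
\]
and let $\sT(d,f)$ be the solution $\widetilde f\in X$ of
$-\Delta\widetilde f=\sigma(f)$. By Lemma \ref{lem:compact}, $\sT$ is continuous, and it
is compact on each set $[0,\nu]\times\sO_\nu$.

If $f=\sT(d,f)$, then $V'=G+\sigma W$, and hence $\sigma V^3=-d^2V'$. This says that
$\sigma=FF'$, with $F=d/V\in C^{1,1/2}[0,\Lambda]$. Thus \eqref{eq:GS} and \eqref{eq:FV}
hold, and $(f,F(f))$ is a regular equilibrium with displacement $d$. Its current
$\curl B=F'(f)B$ is H\"older continuous.

\medskip\noindent
{\bf Second step.}
Let $\sC$ be the connected component of $(0,\log r)$ in the set of all
$(d,f)\in[0,\infty)\times\sO$ with $f=\sT(d,f)$. Then $\sC$ is not compact. This is the
continuation principle of Leray and Schauder \cite{LeS}, and the argument is as follows.
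The solution set is locally compact. If $\sC$ were compact, it would therefore have a
relatively open neighbourhood in $[0,\infty)\times X$, contained in some
$[0,\nu]\times\sO_\nu$, with no solution on its boundary. The degree of
$\mathrm{id}-\sT(d,\cdot)$ on the slices of this neighbourhood would be independent of
$d$. But it equals $1$ for $d=0$, where $\sT$ is the constant map $\log r$, and it
equals $0$ for large $d$.

By part (i) and connectedness, $d<d_1$ on $\sC$. The map $(d,f)\mapsto F(f)$ is
continuous with values in $C(\cO)$. It remains to show that the current is unbounded
on $\sC$.

\medskip\noindent
{\bf Third step.}
Suppose that $|\curl B|\le A$ on $\sC$. Then $|\Delta f|\le A$, so that $f$ is bounded
in $X$ and $\nabla f$ is uniformly log-Lipschitz. Since $|B|\ge1/R$ on the plates, also
$|F'|\le AR$. We claim that $|\nabla f|$ has a positive lower bound on $\sC$. Then $\sC$
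is a closed subset of some $[0,\nu]\times\sO_\nu$, so it is compact, which contradicts
the second step.

If the claim fails, there are $(d^j,f^j)\in\sC$ and $x^j\in\Omega$ with
$\nabla f^j(x^j)\to0$. We may assume that $d^j\to d$, $x^j\to x$ and $f^j\to f$ in
$C^1(\cO)$. The corresponding functions $V^j$ have a positive lower bound. If $d=0$,
then $F^j=d^j/V^j$ tends to zero uniformly, and so does $\Delta f^j$. Hence $f=\log r$,
which has no critical point. Therefore $d>0$. From
\[
|\Omega|=\int_0^\Lambda\frac{d^j}{F^j}\,dc
\ge d^j\int_0^{\Lambda/2}\frac{d\tau}{\min F^j+AR\tau}
\]
we see that $\min F^j$ stays away from zero, so the $V^j$ are uniformly bounded.

Now $V^j(c)$ is the time taken by the flow of $(\partial_2f^j,-\partial_1f^j)$ to
traverse the curve $\{f^j=c\}$. The trajectory from $x^j$ thus reaches a plate in a
bounded time. In the limit we obtain a trajectory of $(\partial_2f,-\partial_1f)$ from
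the zero $x$ of this field to a point of a plate, where $|\nabla f|\ge1/R$. This
contradicts Osgood's uniqueness theorem, because the field is log-Lipschitz.
\end{proof}

\section*{Appendix: Level curves and connectivity}

We collect the elementary facts about (A2) and (A3) that were used above.

For $f\in C(\cO)$, condition (A2) holds if and only if every connected component of each
of the sets $\{f>c\}$ and $\{f<c\}$ in $\cO$ meets $\partial\Omega$. Indeed, a component
that misses $\partial\Omega$ is an open set on whose boundary $f=c$, and it violates
(A2). Conversely, if $\max_{\overline U}f>c>\max_{\partial U}f$, then a component of
$\{f>c\}$ is contained in $U$, and minima are treated likewise. In particular, (A2)
holds if $f$ is non-decreasing in $r$.

Now let $f\in C^1(\cO)$ with $f=\log r$ on $\partial\Omega$ and $\nabla f\ne0$ on $\cO$.
Then $f$ has no local extremum in $\Omega$, so (A2) holds and $0<f<\Lambda$ in $\Omega$.
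For $0<c<\Lambda$, the set $\{f=c\}$ is a compact $C^1$ curve. It meets $\partial\Omega$
transversally, at the two points of the plates with $r=e^c$. It has no closed component,
since such a component would enclose a critical point. Hence it is a single arc joining
these two points, and its length is at least $2e^c\sin(\beta/2)$.

If $b$ is continuous as well, each field line of $B=(\partial_2f,-\partial_1f,b)$ in $D$
projects onto one of these arcs, traversed with speed $|\nabla f|$ from $\theta=\beta$
to $\theta=0$. Along it, $z$ increases by
\[
\int_{\{f=c\}}b\,\frac{dl}{|\nabla f|},
\]
which is a continuous function of $c$. By the coarea formula, this function equals $d$
identically if and only if (A3) holds. In that case the second stream function is
$g=z+\gamma$, where $\gamma(x)$ is the integral of $b\,dl/|\nabla f|$ along the level
curve from $x$ to the plate $\theta=0$. It is constant on field lines and has the
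boundary values stated in the Introduction. Whenever $\gamma$ is of class $C^1$, we have
$b=\nabla f\wedge\nabla\gamma$, that is, $B=\nabla f\times\nabla g$.

\begin{thebibliography}{99}

\bibitem{Aly} J. J. Aly, Nonequilibrium in sheared axisymmetric force-free magnetic
fields, \emph{Astrophys. J.} 439 (1995), L63--L66.

\bibitem{An} S. K. Antiochos, The topology of force-free magnetic fields and its
implications for coronal activity, \emph{Astrophys. J.} 312 (1987), 886--894.

\bibitem{Bi} M. Bineau, On the existence of force-free magnetic fields,
\emph{Comm. Pure Appl. Math.} 25 (1972), 77--84.

\bibitem{BW} B. Buffoni and E. Wahl\'en, Steady three-dimensional rotational flows: an
approach via two stream functions and Nash--Moser iteration, \emph{Anal. PDE} 12 (2019),
1225--1258.

\bibitem{CGS} L. Caffarelli, N. Garofalo and F. Seg\`ala, A gradient bound for entire
solutions of quasi-linear equations and its consequences, \emph{Comm. Pure Appl. Math.}
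47 (1994), 1457--1473.

\bibitem{CPH} S. Candelaresi, D. I. Pontin and G. Hornig, Magnetic field relaxation and
current sheets in an ideal plasma, \emph{Astrophys. J.} 808 (2015), 134.

\bibitem{CV} K. Cieliebak and E. Volkov, A note on the stationary Euler equations of
hydrodynamics, \emph{Ergodic Theory Dynam. Systems} 37 (2017), 454--480.

\bibitem{CLS} S. C. Cowley, D. W. Longcope and R. N. Sudan, Current sheets in MHD
turbulence, \emph{Phys. Rep.} 283 (1997), 227--251.

\bibitem{EP} A. Enciso and D. Peralta-Salas, Obstructions to topological relaxation for
generic magnetic fields, \emph{Arch. Ration. Mech. Anal.} 249 (2025).

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential
Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem{GHS} H. Grad, P. N. Hu and D. C. Stevens, Adiabatic evolution of plasma
equilibrium, \emph{Proc. Nat. Acad. Sci. USA} 72 (1975), 3789--3793.

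\bibitem{GR} H. Grad and H. Rubin, Hydromagnetic equilibria and force-free fields,
\emph{Proc. 2nd UN Conf. on the Peaceful Uses of Atomic Energy} 31 (1958), 190--197.

\bibitem{KNW} R. Kaiser, M. Neudert and W. von Wahl, On the existence of force-free
magnetic fields with small nonconstant $\alpha$ in exterior domains,
\emph{Comm. Math. Phys.} 211 (2000), 111--136.

\bibitem{LS} P. Laurence and E. Stredulinsky, A new approach to queer differential
equations, \emph{Comm. Pure Appl. Math.} 38 (1985), 333--355.

\bibitem{LeS} J. Leray and J. Schauder, Topologie et \'equations fonctionnelles,
\emph{Ann. Sci. \'Ecole Norm. Sup.} 51 (1934), 45--78.

\bibitem{LRCS} A. W. Longbottom, G. J. Rickard, I. J. D. Craig and A. D. Sneyd, Magnetic
flux braiding: force-free equilibria and current sheets, \emph{Astrophys. J.} 500 (1998),
471--482.

\bibitem{Low} B. C. Low, Topological nature of the Parker magnetostatic theorem,
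\emph{Phys. Plasmas} 30 (2023), 012903.

\bibitem{LW} B. C. Low and R. Wolfson, Spontaneous formation of electric current sheets
and the origin of solar flares, \emph{Astrophys. J.} 324 (1988), 574--581.

\bibitem{Mo} L. Modica, A gradient bound and a Liouville theorem for nonlinear Poisson
equations, \emph{Comm. Pure Appl. Math.} 38 (1985), 679--684.

\bibitem{Pa72} E. N. Parker, Topological dissipation and the small-scale fields in
turbulent gases, \emph{Astrophys. J.} 174 (1972), 499--510.

\bibitem{Pa94} E. N. Parker, \emph{Spontaneous Current Sheets in Magnetic Fields},
Oxford University Press, 1994.

\bibitem{PH} D. I. Pontin and G. Hornig, The Parker problem: existence of smooth
force-free fields and coronal heating, \emph{Living Rev. Sol. Phys.} 17 (2020), 5.

\bibitem{Sy} S. I. Syrovatskii, Formation of current sheets in a plasma with a frozen-in
strong magnetic field, \emph{Sov. Phys. JETP} 33 (1971), 933--940.

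\bibitem{Uz} D. A. Uzdensky, Partial field opening and current sheet formation in the
disk magnetosphere, \emph{Astrophys. J.} 572 (2002), 432--444.

\bibitem{vB} A. A. van Ballegooijen, Electric currents in the solar corona and the
existence of magnetostatic equilibrium, \emph{Astrophys. J.} 298 (1985), 421--430.

\bibitem{ZHQB} Y. Zhou, Y.-M. Huang, H. Qin and A. Bhattacharjee, Constructing current
singularity in a 3D line-tied plasma, \emph{Astrophys. J.} 852 (2018), 3.

\end{thebibliography}

\end{document}
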